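\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Online Packet Scheduling for Stochastic Arrivals:\\
A Square-Root Law for Delay via Discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a network in which unit-size packets arrive at random on fixed routes of at most $d$ links, and every link has load at most $\rho<1$. A scheduler decides online which packet each link sends next. Classical queueing theory gives mean delay $O(d/(1-\rho))$, which is one congested queue for every hop. Does a packet really have to pay for each of its hops?

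We show that it does not. Every such network has an online policy with mean delay $O\big(\sqrt d\log d/(1-\rho)+d^2\log d\big)$ on every route, however many links and routes there are. We also give a network on which every policy, even an offline one, has mean delay $\Omega\big(\sqrt d/(1-\rho)\big)$. This determines the optimal worst-case delay up to a factor $O(\log d)$ whenever $1-\rho\le d^{-3/2}$, and in particular in heavy traffic. The proof reduces scheduling to a stochastic online discrepancy problem.
\end{abstract}

\section{Introduction}

A \emph{network} consists of finitely many links and finitely many routes, where a route is a sequence of at most $d$ distinct links. Packets arrive on route $r$ at rate $\lambda_r>0$ and must cross its links in order. A link sends one packet at a time and needs one time unit to do so. The \emph{load} of the network is
\[
\rho ~\overset{\mathrm{def}}{=}~ \max_v \rho_v, \qquad\text{where}\qquad \rho_v~\overset{\mathrm{def}}{=}~\sum_{r\ni v}\lambda_r .
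\]

The standard estimate of delay goes back to Kleinrock~\cite{Kle64} and adds one queueing delay per hop. Product-form theory makes it exact: if every link uses processor sharing, then route $r$ has mean delay $\sum_{v\in r}1/(1-\rho_v)$~\cite{Kel79}. Product-form networks can be emulated without preemption, so $O(d/(1-\rho))$ is achievable in every network~\cite{EMPS06,JS08}. To our knowledge this is the best general guarantee as $\rho\to1$. The evident lower bound is only $\Omega(d+1/(1-\rho))$, from the length of a route and the queue at a single link. The gap between the product and the sum already appears in the analysis of greedy hypercube routing by Stamoulis and Tsitsiklis~\cite{ST94}.

For single-hop switched networks, Shah, Walton and Zhong~\cite{SWZ14} ask how the performance of the best online policy depends on the load and on the structure of the network. We study this question for multi-hop networks, where the basic structural parameter is the route length.

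\begin{quote}
\emph{How does the best delay that can be guaranteed in a heavily loaded network grow with the number of hops?}
\end{quote}

\subsection{Our Results}

\noindent\textbf{Online Packet Scheduling:} \emph{Suppose packets arrive on the routes as independent Poisson processes of known rates $\lambda_r$, and the network starts empty. A central policy sees the past and decides when each packet crosses each link, without preemption. What is the smallest possible mean delay?}

\smallskip
The \emph{delay} of a packet is the time from its arrival until it has crossed its last link. It includes any wait at the source. The \emph{mean delay} of route $r$ is
\[
\Delta_r~\overset{\mathrm{def}}{=}~\limsup_{T\to\infty}\frac{1}{\lambda_rT}\,\E\big[\text{total delay of the packets arriving on $r$ during $[0,T]$}\big].
\]
We assume $d\ge2$ throughout, and all implicit constants are absolute. Our results also hold in slotted time, because rounding all starting times up to integers keeps a schedule feasible and adds at most $1$ to each delay.

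\begin{theorem}\label{thm:upper}
Every network with routes of at most $d$ links and load $\rho<1$ has a randomized online policy under which every route $r$ satisfies
\[
\Delta_r~=~O\Big(\frac{\sqrt d\,\log d}{1-\rho}+d^2\log d\Big).
\]
\end{theorem}

The square root cannot be improved.

\begin{theorem}\label{thm:lower}
For every $d\ge2$ and $\rho\in(0,1)$ there is a network with at most $2d$ links, routes of at most $d$ links and load $\rho$ in which every policy, online or offline, has
\[
\max_r\Delta_r~=~\Omega\Big(d+\frac{\sqrt d}{1-\rho}\Big).
\]
\end{theorem}

So for $1-\rho\le d^{-3/2}$ the answer is $\sqrt d/(1-\rho)$, up to a factor $O(\log d)$ that depends neither on the load nor on the size of the network.

\subsection{Applications to Structured Networks}

The factor $\sqrt d$ is the familiar bound of discrepancy theory for a matrix whose columns have at most $d$ ones. Our proof gives more when the link--route incidence matrix has smaller discrepancy.

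\begin{defn}
A \emph{$\gamma$-factorization} of a network assigns vectors $p_v$ to links and $q_r$ to routes, all in one Euclidean space, such that $|p_v|\le1$, $|q_r|\le\gamma$ and $\ip{p_v}{q_r}=\mathbf 1[v\in r]$.
\end{defn}

The least possible $\gamma$ is the $\gamma_2$ norm of the incidence matrix. For a network with $m$ links it is at most $O(\log m)$ times the hereditary discrepancy~\cite{MNT20}.

\begin{theorem}\label{thm:gamma}
If the network has a $\gamma$-factorization, then Theorem~\ref{thm:upper} holds with $\gamma$ in place of $\sqrt d$.
\end{theorem}

Theorem~\ref{thm:upper} is the case where $p_v$ is a coordinate vector and $q_r$ is the indicator vector of $r$. Embedding intervals into a tree gives a much better factorization for geometric routes.

\begin{cor}\label{cor:intervals}
Suppose the links can be ordered so that every route is a union of at most $\kappa$ intervals. Then some online policy has $\Delta_r=O\big(\sqrt\kappa\log^2d/(1-\rho)+d^2\log d\big)$ for every $r$.
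\end{cor}

This applies with $\kappa=O(1)$ to rings, and to meshes and tori of fixed dimension with dimension-order routes. The rates are arbitrary.

\subsection{Our Approach via Online Rate Balancing}

A link of load $1-\eps$ necessarily has a backlog that fluctuates by about $1/\eps$. But this backlog need not sit at the link. A packet that waits at its source is backlog for all of its links at once.

Give every link $v$ a price $y_v$ of order $1/\eps$, and hold the packets of route $r$ at the source for time about $W+\sum_{v\in r}y_v$, where $W$ is a common offset. Product-form networks behave in heavy traffic as if $W=0$ and the prices were independent and \emph{nonnegative}, so that the sum has order $d/\eps$ (compare~\cite{KKLW09}). We let the prices take both signs. The sum then has order $\sqrt d/\eps$, and an offset only slightly larger keeps the holding times positive. The task is to move the prices so that the released traffic is smooth on all links simultaneously.

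\smallskip
\noindent\textbf{Online Rate Balancing:} \emph{Suppose every route emits a Poisson stream of tokens, and in each round we may speed up or slow down each stream. Can we avoid bursts on every link while no stream gets far ahead of or behind its schedule?}

\smallskip
\noindent\textbf{Solving Online Rate Balancing.}
Our analysis resembles that of Jiang, Kulkarni and Singla~\cite{JKS19} for stochastic online discrepancy. They track hyperbolic cosines of the imbalances and split the change into a linear term, which the algorithm controls, and a quadratic term, which it does not. Their Separation Lemma uses the arrival distribution to show that the linear term wins on average, although the coordinates are correlated. They then turn the discrepancy bound into a guarantee for an allocation problem.

We have no signs to choose, so our linear term comes from the speeds. Changing the prices moves the link backlogs through the matrix $\Lambda=\sum_r\lambda_rq_rq_r^\top$. The same matrix is the covariance of the arrivals. This is why the linear term beats the quadratic one in every direction, however the routes overlap (Lemma~\ref{lem:drift}). Bounding the potential in all directions by one induction is an idea of Alweiss, Liu and Sawhney~\cite{ALS21}.

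\smallskip
\noindent\textbf{Solving Online Packet Scheduling.}
Each route reads its own record of arrivals at the chosen speed and releases the packets it finds. These cross the network on a timetable. In a large network a few links will see a burst anyway, and we cannot afford a union bound. Such a link closes briefly, and its routes skip part of their records \emph{without reading it}. The skipped packets are then conditionally Poisson and few, so a simple backup rule can deliver them. This keeps both $\log m$ and $\log(1/\eps)$ out of the bound.

\subsection{Further Related Work and Open Problems}

Stochastic online discrepancy was developed further by Bansal et al.~\cite{BJSS20}, who use the covariance of the arrivals to handle correlations. Optimal bounds against oblivious adversaries are in~\cite{KRR24,Ade26}. Feedback on the rate of a random stream also drives online thinning~\cite{DFGR19,EJJ26}. There, samples may be discarded, whereas every packet must be delivered.

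Leighton, Maggs and Rao~\cite{LMR94} schedule a fixed set of packets in time $O(\text{congestion}+\text{dilation})$, and Andrews et al.~\cite{AFHLZ00} give dynamic versions for load bounded away from one. We borrow the initial delay followed by per-hop deadlines from this line of work. Smoothing traffic at its source is classical~\cite{Cru91}, and so is the freedom to choose where workload is held in heavy traffic~\cite{Har00}. Recent work on queue-size scaling and heavy-traffic optimality~\cite{XZ19,AW26,XSRG26} concerns switches, which are single-hop systems.

We leave three questions open. The first is whether the factor $\log d$ is needed. The second is the optimal delay for $1-\rho\gg d^{-3/2}$, where the term $d^2\log d$ dominates and our bounds do not match. Finally, our policy is centralized and knows the rates, while the product-form policies are local. Can a local policy achieve the square root?

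\subsection{Roadmap}
Section~\ref{sec:balance} solves Online Rate Balancing. Section~\ref{sec:reduction} deduces Theorem~\ref{thm:gamma}, and hence Theorem~\ref{thm:upper}. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}, and Section~\ref{sec:intervals} proves Corollary~\ref{cor:intervals}.

\section{Online Rate Balancing}\label{sec:balance}

Fix a network with a $\gamma$-factorization. Necessarily $\gamma\ge1$, and we may assume $\gamma\le\sqrt d$. Put
\[
\eps~\overset{\mathrm{def}}{=}~\min\Big\{1-\rho,\ \frac{\gamma}{8d^2}\Big\},
\]
so that every link has load at most $1-\eps$. For a sufficiently large absolute constant $K\ge12$, define
\begin{gather*}
\ell=K\ln d,\qquad \eta=\gamma/d,\qquad b=2\eta\ell/\eps,\qquad s=16b,\qquad W=ds,\\
\tau=b^2/\ell,\qquad n=\lceil48d/\eta\rceil,\qquad u=1+\eps/2 .
\end{gather*}
Here $s$ will be the time allowed per hop, and $W=32\gamma\ell/\eps$ is the scale of the final delay. These choices give
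\begin{equation}\label{eq:params}
\ell\ge8,\quad \eta\le1,\quad n\le49d^2,\quad b\ge16d\ell,\quad W\le\tau,\quad
\frac{\eps\tau}2=\eta b,\quad 3W\le\frac{n\eps\tau}2\le4W .
\end{equation}

The problem runs during $[0,n\tau]$, and round $k$ is the interval $((k-1)\tau,k\tau]$. Before round $k$ the algorithm picks a \emph{speed} $u_r(k)\in[0,2]$ for each route. Given the past, the routes then issue \emph{tokens} during the round as independent Poisson processes of rates $\lambda_ru_r(k)$. A token issued at time $t$ is \emph{due} at the $h$th link of its route at time $t+(h-1)s$.

We measure two things. Let $T_r(t)$ be the integral of the speed of $r$ over $[0,t]$. The \emph{lag} of $r$ is
\[
Z_r~\overset{\mathrm{def}}{=}~\max_{0\le t\le n\tau}|T_r(t)-ut| .
\]
A closed interval $J$ is \emph{overfull} for link $v$ if at least $|J|+15b$ tokens are due at $v$ during $J$. Let $A_v$ be the largest number of pairwise disjoint overfull intervals for $v$. We write $\|X\|_p=(\E|X|^p)^{1/p}$.

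\begin{theorem}\label{thm:balance}
There is an algorithm for Online Rate Balancing such that, for every route $r$ and every link $v$,
\[
\big\|(Z_r-db)^+\big\|_2~\le~\frac{b}{4d}\qquad\text{and}\qquad \|A_v\|_2~\le~\frac1{64d^3}.
\]
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:balance} using a Price Based Algorithm}

Define the symmetric matrices
\[
\Lambda~\overset{\mathrm{def}}{=}~\sum_r\lambda_rq_rq_r^\top\qquad\text{and}\qquad G~\overset{\mathrm{def}}{=}~(\Lambda+\eta I)^{-1}.
\]
Let $N_r(k)$ be the number of tokens of $r$ in round $k$, and let $\xi_k=\sum_r\big(N_r(k)-\lambda_r\tau u_r(k)\big)q_r$. The algorithm keeps a price vector $y_k$. It starts from $y_0=\delta_0=0$, and after round $k$ it sets
\begin{equation}\label{eq:update}
\delta_k~=~G(\xi_k-\eta^2y_{k-1}),\qquad y_k~=~y_{k-1}+\delta_k .
\end{equation}
The speed $u_r(k)$ is the point of $[0,2]$ nearest to $u-\ip{q_r}{\delta_{k-1}}/\tau$.

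Put $\beta=e^{-\ell/64}=d^{-K/64}$. Below, $\poly(d)$ denotes a quantity at most $d^c$ for an absolute constant $c$ that does not depend on $K$.

\begin{defn}
A random variable $X$ is \emph{tame} if $\p[|X|>b+x]\le2\beta^4e^{-x/b}$ for all $x\ge0$.
\end{defn}

Integrating the tail shows that a tame variable satisfies
\begin{equation}\label{eq:tame}
\big\|(|X|-b)^+\big\|_4\le3\beta b\qquad\text{and}\qquad\|X\|_4\le4b .
\end{equation}

For a link $v$, let $M_{v,k}(t)$ be the number of tokens of round $k$ that are due at $v$ by time $t$, minus its conditional mean given the earlier rounds. Given those rounds, $M_{v,k}$ is a compensated Poisson process whose total mean is at most $2\tau$.

\begin{lemma}\label{lem:tame}
For every round $k$, the following variables are tame:
\begin{enumerate}
\item[(a)] $\eta\ip{p}{y_k}$, for every fixed vector $p$ with $|p|\le1$;
\item[(b)] $\ip{x}{\delta_k}$, where either $x=q_r/d$ for a route $r$, or $x=\sum_{r\in R}\lambda_rq_r$ for a set $R$ of routes through a common link;
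\item[(c)] $\sup_t|M_{v,k}(t)|$, for every link $v$.
\end{enumerate}
\end{lemma}

We also need a crude bound on oscillations, which is proved in Appendix~\ref{app}.

\begin{fact}\label{fact:cross}
The largest number of pairwise disjoint closed intervals $[t,t']$ with $M_{v,k}(t')-M_{v,k}(t-)\ge b/n$ has $L^4$ norm $O(n^2)$.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:balance}]
Define the truncation error $e_r(k)$ by
\[
\tau u_r(k)~=~\tau u-\ip{q_r}{\delta_{k-1}}+e_r(k).
\]
Since $1\le u\le3/2$ and $\tau/2\ge db$, we have $|e_r(k)|\le d\big(|\ip{q_r/d}{\delta_{k-1}}|-b\big)^+$. Lemma~\ref{lem:tame}(b) and~\eqref{eq:tame} give
\begin{equation}\label{eq:clip}
\|e_r(k)\|_4~\le~3\beta db .
\end{equation}

\noindent\textbf{The lag.}
The function $T_r(t)-ut$ is linear in each round. At $t=k\tau$ it equals $-\ip{q_r}{y_{k-1}}+\sum_{j\le k}e_r(j)$. By Lemma~\ref{lem:tame}(a), $\ip{q_r}{y_{k-1}}=d\cdot\eta\ip{q_r/\gamma}{y_{k-1}}$ is $d$ times a tame variable. Summing~\eqref{eq:tame} and~\eqref{eq:clip} over the rounds, we get
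\begin{equation}\label{eq:lag}
\big\|(Z_r-db)^+\big\|_4~\le~6n\beta db .
\end{equation}

\noindent\textbf{Overfull intervals are unlikely.}
Fix a link $v$ and write $M_k=M_{v,k}$. For $1\le h\le d$, let $x_h$ be the sum of $\lambda_rq_r$ over the routes that have $v$ among their first $h$ links. The factorization gives $x_d=\Lambda p_v$. Let $\mathcal G$ be the event that, for all $k$ and $h$,
\[
\eta|\ip{p_v}{y_k}|\le b,\qquad |\ip{x_h}{\delta_k}|\le b,\qquad \sup_t|M_k(t)|\le b,
\qquad\text{and}\qquad \sum_{j=1}^n\sum_{r\ni v}\lambda_r|e_r(j)|\le b .
\]
By Lemma~\ref{lem:tame}, and by~\eqref{eq:clip} with Markov's inequality,
\begin{equation}\label{eq:bad}
\p[\mathcal G^c]~\le~2\beta^4n(d+2)+(3\beta nd)^4~\le~\poly(d)\,\beta^4 .
\end{equation}
We claim that $A_v=0$ on $\mathcal G$.

If $v$ is the $h$th link of $r$, let $\alpha_{r,k}(t)\in[0,1]$ be the fraction of round $k$ that lies before time $t-(h-1)s$. The number of tokens due at $v$ by time $t$ is
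\begin{equation}\label{eq:count}
\sum_kM_k(t)+\sum_k\sum_{r\ni v}\lambda_r\tau u_r(k)\alpha_{r,k}(t)~=~S(t)+E(t)+\sum_kD_k(t),
\end{equation}
where
\begin{gather*}
S(t)=u\tau\sum_k\sum_{r\ni v}\lambda_r\alpha_{r,k}(t),\qquad
E(t)=\sum_k\sum_{r\ni v}\lambda_r\alpha_{r,k}(t)e_r(k),\\
D_k(t)=M_k(t)-\Big\langle\sum_{r\ni v}\lambda_r\alpha_{r,k}(t)q_r,\ \delta_{k-1}\Big\rangle .
\end{gather*}
The slope of $S$ is at most $u\rho_v\le1-\eps/2$. On $\mathcal G$, the total variation of $E$ is at most $b$.

The coefficient $\alpha_{r,k}(t)$ depends on $r$ only through $h$, and is nonincreasing in $h$. Summation by parts therefore writes $\sum_{r\ni v}\lambda_r\alpha_{r,k}(t)q_r$ as a convex combination of $0,x_1,\dots,x_d$. Hence $|D_k(t)|\le2b$ on $\mathcal G$.

Next, $D_k(t)=0$ for $t\le(k-1)\tau$. Since $ds\le\tau$, for $t\ge(k+1)\tau$ we have $D_k(t)=\ip{p_v}{\xi_k-\Lambda\delta_{k-1}}$. By~\eqref{eq:update}, $\xi_k=\Lambda\delta_k+\eta\delta_k+\eta^2y_{k-1}$, so these final values telescope:
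\[
\sum_{k\le j}\ip{p_v}{\xi_k-\Lambda\delta_{k-1}}~=~\ip{x_d}{\delta_j}+\eta\ip{p_v}{y_j}+\eta^2\sum_{k<j}\ip{p_v}{y_k}.
\]
Let $j(t)$ be the number of rounds $k$ with $(k+1)\tau\le t$. At most two other rounds have $D_k(t)\ne0$. So on $\mathcal G$, for all $t$,
\[
\Big|\sum_kD_k(t)-F(t)\Big|\le6b,\qquad\text{where}\quad F(t)=\eta^2\sum_{k<j(t)}\ip{p_v}{y_k}.
\]
The step function $F$ jumps only at multiples of $\tau$, and each jump has size at most $\eta b=\eps\tau/2$. Its jumps in a closed interval $J$ thus add up to at most $\eps|J|/2+b$. By~\eqref{eq:count}, the number of tokens due during $J$ is at most
\[
(1-\eps/2)|J|+b+12b+\big(\eps|J|/2+b\big)~=~|J|+14b .
\]
This proves the claim.

\smallskip
\noindent\textbf{Overfull intervals are few.}
We no longer assume $\mathcal G$. Write the count~\eqref{eq:count} as $S+\sum_kM_k+V$. Truncation only moves a speed towards $u$, so the total variation of $V$ is at most $\sum_k\sum_{r\ni v}\lambda_r|\ip{q_r}{\delta_{k-1}}|$. By~\eqref{eq:tame}, this has $L^4$ norm at most $4ndb$.

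On an overfull interval, either $V$ increases by at least $b$ or some $M_k$ increases by at least $b/n$. Fact~\ref{fact:cross} now gives $\|A_v\|_4\le4nd+O(n^3)\le\poly(d)$. By the claim, H\"older's inequality and~\eqref{eq:bad},
\[
\|A_v\|_2~\le~\|A_v\|_4\cdot\p[\mathcal G^c]^{1/4}~\le~\poly(d)\,\beta .
\]
Since $\beta=d^{-K/64}$, this bound and~\eqref{eq:lag} prove the theorem for large enough $K$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:tame} using a Drift Lemma}

We use one hyperbolic cosine potential for each direction $\theta$:
\[
\Phi_k(\theta)~\overset{\mathrm{def}}{=}~\E\big[\cosh\ip{\theta}{y_k}\big].
\]

\begin{lemma}[Drift Lemma]\label{lem:drift}
If $|\theta|\le1/d$, then $\Phi_k(\theta)\le\exp(2\tau|\theta|^2/\eta^2)$ for every $k$.
\end{lemma}

The next two facts are proved in Appendix~\ref{app}. Put $a=\ell/(8b)$, and note that $a\le1/d$ by~\eqref{eq:params}.

\begin{fact}\label{fact:mgf}
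Let $z$ be a fixed vector with $|\ip{z}{q_r}|\le1$ for all $r$, and let $Y$ be determined by the first $k-1$ rounds. Then $\E[\cosh(Y+\ip z{\xi_k})]\le\E[\cosh Y]\cdot\exp(2\tau z^\top\Lambda z)$.
\end{fact}

\begin{fact}\label{fact:tail}
If $\E[\cosh(aX)]\le\exp(4\tau a^2)$, then $X$ is tame. If such an $X$ is the final value of a right-continuous martingale $M$, then $\sup_t|M(t)|$ is tame.
\end{fact}

We will use repeatedly that
\begin{equation}\label{eq:matrix}
0\preceq G\preceq\eta^{-1}I\qquad\text{and}\qquad G\Lambda G=G-\eta G^2\preceq G .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:tame} from the Drift Lemma]
In each case we check the hypothesis of Fact~\ref{fact:tail}. For (a), apply the Drift Lemma with $\theta=a\eta p$. For (c), the final value of $M_{v,k}$ is $\ip{p_v}{\xi_k}$. Apply Fact~\ref{fact:mgf} with $Y=0$ and $z=ap_v$, and use $p_v^\top\Lambda p_v=\rho_v\le1$.

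For (b), we first show that $x^\top Gx\le1$. If $x=q_r/d$, then $x^\top Gx\le\gamma^2/(\eta d^2)=\eta\le1$. If $x=\sum_{r\in R}\lambda_rq_r$, then $\sum_{r\in R}\lambda_r\le1$, and Cauchy--Schwarz gives
\[
(x^\top Gx)^2~=~\Big(\sum_{r\in R}\lambda_r\ip{q_r}{Gx}\Big)^2~\le~x^\top G\Lambda Gx~\le~x^\top Gx .
\]
In both cases it follows that $|Gx|^2\le1/\eta$, and that for every route $r'$,
\[
|\ip{Gx}{q_{r'}}|~\le~(q_{r'}^\top Gq_{r'})^{1/2}~\le~\gamma/\sqrt\eta~\le~d .
\]
By~\eqref{eq:update}, $\ip{x}{\delta_k}=\ip{Gx}{\xi_k}-\eta^2\ip{Gx}{y_{k-1}}$. Fact~\ref{fact:mgf} with $z=aGx$, followed by the Drift Lemma, gives
\[
\E[\cosh(a\ip{x}{\delta_k})]~\le~\Phi_{k-1}(a\eta^2Gx)\,e^{2\tau a^2}~\le~e^{2\tau a^2\eta+2\tau a^2}~\le~e^{4\tau a^2}.\qedhere
\]
\end{proof}

\subsection{Proof of the Drift Lemma}

\begin{proof}[Proof of Lemma~\ref{lem:drift}]
We induct on $k$, starting from $\Phi_0=1$. Fix $\theta$ with $|\theta|\le1/d$ and put $\theta'=\theta-\eta^2G\theta$. Then
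\[
\ip{\theta}{y_k}~=~\ip{\theta'}{y_{k-1}}+\ip{G\theta}{\xi_k}.
\]
The gain from the linear term and the loss from the quadratic term are measured by
\[
L~\overset{\mathrm{def}}{=}~\theta^\top G\theta\qquad\text{and}\qquad Q~\overset{\mathrm{def}}{=}~\theta^\top G\Lambda G\theta .
\]
Since $0\preceq\eta^2G\preceq I$, we have $|\theta'|^2\le|\theta|^2-\eta^2L$. In particular, the induction hypothesis applies to $\theta'$. Also $|\ip{G\theta}{q_r}|\le|\theta|\gamma/\eta\le1$ for all $r$, so Fact~\ref{fact:mgf} gives
\[
\Phi_k(\theta)~\le~\Phi_{k-1}(\theta')\,e^{2\tau Q}~\le~\exp\Big(\frac{2\tau|\theta|^2}{\eta^2}-2\tau L+2\tau Q\Big).
\]
Finally, $Q\le L$ by~\eqref{eq:matrix}.
\end{proof}

\section{Online Packet Scheduling}

\subsection{From Online Rate Balancing to Online Packet Scheduling}\label{sec:reduction}

We keep the parameters of Section~\ref{sec:balance}. Divide the arrivals into \emph{epochs} of length $P=n\tau+2W$. We describe the policy for the packets that arrive during $[0,P)$. Later epochs are handled in the same way, with fresh randomness.

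The epoch has a clock that shows $t$ at real time $t+5W$. It has exclusive use of the links during clock times $[0,P)$. Packets are released during $[0,n\tau]$, the network drains during the next $W$ time units, and the last $W$ time units are the \emph{backup period}. All packets of the epoch arrive before the backup period starts.

\smallskip
\noindent\textbf{Releasing packets.}
We run the algorithm of Theorem~\ref{thm:balance} on tokens produced as follows. Each route $r$ has a \emph{head} that moves along its record of arrival times. At clock time $t\le n\tau$ the head is at
\[
R_r(t)~\overset{\mathrm{def}}{=}~T_r(t)-\max_{0\le t'\le t}\big(T_r(t')-t'-5W\big)^+ .
\]
In words, it moves at the chosen speed but never overtakes real time. Thus $0\le\dot R_r\le\dot T_r\le2$. Since $ut'\le t'+4W$ by~\eqref{eq:params}, the maximum above is at most $Z_r$, and so
\begin{equation}\label{eq:head}
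R_r(t)~\ge~ut-2Z_r .
\end{equation}

Each link is either open or closed, and starts the epoch open. Route $r$ is \emph{reading} at time $t$ if $R_r(t)<P$ and all its links are open just before $t$. When the head of a reading route passes the arrival time of a packet, the packet is \emph{released} and counts as a token. The policy also generates dummy tokens on $r$, at rate
\[
\lambda_r\big(\dot T_r(t)-\dot R_r(t)\,\mathbf 1[r\text{ is reading}]\big).
\]
Dummy tokens enter~\eqref{eq:update} but are never transmitted. Packets of the epoch that have not been released by time $n\tau$ are \emph{deferred}.

\smallskip
\noindent\textbf{Sending released packets.}
Each link keeps a list, which starts empty. When a packet is released, each link of its route adds the packet's due time at that link to its list. If this causes some closed interval $J$ to contain at least $|J|+15b$ entries, the link closes for time $W$ and then reopens with a new, empty list. Closing only stops further releases. Every link sends all its listed packets in order of due time, each as early as possible but not before it is due.

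\smallskip
\noindent\textbf{Sending deferred packets.}
Split the backup period into $\lfloor s\rfloor$ phases of length $d$. In each phase, scan all waiting deferred packets, those of the newest epoch first. Select a packet if it shares no link with the packets already selected. The selected packets cross their whole routes during the phase.

\smallskip
The policy is online. The following lemmas describe its three parts.

\begin{lemma}\label{lem:timetable}
The schedule of released packets is feasible, and each is delivered within time $W$ of its release. Link $v$ closes at most $A_v$ times in an epoch.
\end{lemma}

\begin{proof}
A list stops growing as soon as its link closes. So any closed interval $J$ contains at most $|J|+15b+1$ entries of one list. Consider a packet due at $v$ at time $t$, and let $t'\le t$ be the due time that starts its busy period within this list. The packet has crossed $v$ by time
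\[
t'+(t-t')+15b+1~\le~t+s ,
\]
which is its due time at the next link. If $v$ closes at time $t_0$, all entries of its list are at most $t_0+(d-1)s$. They are therefore served by $t_0+W$, and do not interfere with the next list. This proves the first statement.

Each closing exhibits an overfull interval, and we may shrink it until both endpoints are entries of the list. Entries of the next list are at least $t_0+W>t_0+(d-1)s$. Hence different closings give disjoint intervals.
\end{proof}

Let $U_r$ be the length of the part of $[0,P)$ that route $r$ never reads.

\begin{lemma}\label{lem:unread}
The tokens have the distribution required in Online Rate Balancing. Given the history of real and dummy tokens, the numbers of deferred packets on the routes are independent Poisson variables with means $\lambda_rU_r$. Moreover, $\|U_r\|_2\le b/d$.
\end{lemma}

\begin{proof}
Use the filtration generated by the tokens, each labelled real or dummy. The heads and the states of the links evolve deterministically between tokens. Heads move only forwards, and whether a point of a record is read is decided before it is inspected. A Poisson process is independent on disjoint sets, so the unread parts of the records remain independent Poisson processes given the history. This proves the second statement.

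For the same reason, releases on $r$ have intensity $\lambda_r\dot R_r\mathbf 1[r\text{ is reading}]$. Including the dummies, the tokens of $r$ have intensity $\lambda_ru_r(k)$ throughout round $k$. These intensities are fixed before the round, and no two tokens are simultaneous. So the token streams are conditionally independent Poisson processes, which is the first statement.

By~\eqref{eq:head} and~\eqref{eq:params}, the head ends at $R_r(n\tau)\ge P+W-2Z_r$. Each closing of a link of $r$ makes it skip length at most $2W$. Hence
\[
U_r~\le~(2Z_r-W)^++2W\sum_{v\in r}A_v .
\]
Since $W=16db$, Theorem~\ref{thm:balance} bounds the $L^2$ norm of each of the two terms by $b/(2d)$.
\end{proof}

\begin{lemma}\label{lem:backup}
The deferred packets of one epoch on route $r$ have expected total delay at most $\lambda_rPW$.
\end{lemma}

\begin{proof}
Call the given epoch $0$. Let $X_i$ be the number of deferred packets of epoch $i$ whose routes share a link with $r$, including those on $r$ itself. Releases do not depend on the backup periods, so the $X_i$ are independent and identically distributed. The routes that meet $r$ have total rate at most $d$, so $\E X_i\le b$ by Lemma~\ref{lem:unread}.

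Suppose a deferred packet of epoch $0$ on $r$ is still waiting after $j$ backup periods. In each of their $j\lfloor s\rfloor$ phases, a conflicting packet from epochs $0,\dots,j-1$ was sent. Therefore the packet leaves within
\[
\nu~\overset{\mathrm{def}}{=}~\min\big\{j\ge1: X_0+\dots+X_{j-1}\le j\lfloor s\rfloor\big\}
\]
backup periods, and its delay is at most $\nu P+5W\le2\nu P$.

For a fixed integer $j_0$, put $\nu'=\min\{\nu,j_0\}$. Then
\[
(\nu'-1)\lfloor s\rfloor~\le~X_0+\sum_{i\ge1}X_i\,\mathbf 1[\nu'>i].
\]
The event $\nu'>i$ depends only on $X_0,\dots,X_{i-1}$. Taking expectations given epoch $0$ yields $(\lfloor s\rfloor-b)\,\E[\nu'-1\mid\text{epoch }0]\le X_0$. Letting $j_0\to\infty$, we get $\E[\nu\mid\text{epoch }0]\le1+X_0/b$.

Let $Y_r$ count the deferred packets of epoch $0$ on $r$. By Lemma~\ref{lem:unread} and Cauchy--Schwarz,
\[
\E\Big[Y_r\Big(1+\frac{X_0}b\Big)\Big]
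=\lambda_r\,\E\Big[U_r\Big(1+\frac1b+\frac1b\sum_{r'\text{ meets }r}\lambda_{r'}U_{r'}\Big)\Big]
\le\lambda_r\Big(\frac{2b}d+\frac db\cdot\frac{b^2}{d^2}\Big)=\frac{3\lambda_rb}d .
\]
The expected total delay is thus at most $6\lambda_rPb/d\le\lambda_rPW$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gamma}]
A packet released on $r$ at clock time $t$ arrived at real time $R_r(t)$. By Lemma~\ref{lem:timetable}, its delay is at most $t+6W-R_r(t)$. This bound is predictable, and it is at most $6W+2Z_r$ by~\eqref{eq:head}. Releases have intensity at most $2\lambda_r$, and $2\E Z_r\le W$ by Theorem~\ref{thm:balance}. So the released packets of one epoch on $r$ have expected total delay at most
\[
\E\int_0^{n\tau}2\lambda_r\big(t+6W-R_r(t)\big)\,dt~\le~14\lambda_rPW .
\]
Adding Lemma~\ref{lem:backup} and summing over the epochs, we conclude that
\[
\Delta_r~\le~15W~=~\frac{480\gamma\ell}{\eps}~\le~480K\Big(\frac{\gamma}{1-\rho}+8d^2\Big)\ln d.\qedhere
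\]
\end{proof}

\subsection{Lower Bound for Online Packet Scheduling}\label{sec:lower}

Let $k$ be the largest power of two that is at most $d$. Let $H_1,\dots,H_k\in\{-1,+1\}^k$ be the rows of a Hadamard matrix. The network is a path with $k$ stages, where stage $h$ consists of two parallel links $(h,+1)$ and $(h,-1)$. Its routes are the $2k$ vectors $z=\pm H_i$, and route $z$ uses link $(h,z_h)$ at stage $h$. Every route has rate $\rho/k$, so every link has load $\rho$.

The idea is that random arrivals unbalance the two links of each stage. The policy must absorb this imbalance either by idling or by holding packets. We measure both in a single norm. Define
\[
\mathcal K~\overset{\mathrm{def}}{=}~\Big\{\sigma\in[-2,2]^k:\ \Big|\sum_{h\ge j}\sigma_hH_{ih}\Big|\le2\sqrt k\ \text{ for all }i,j\Big\}
\qquad\text{and}\qquad \|x\|_*~\overset{\mathrm{def}}{=}~\max_{\sigma\in\mathcal K}\ip{\sigma}{x}.
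\]
A \emph{suffix} of a route $z$ is a vector $(0,\dots,0,z_j,\dots,z_k)$. Coordinate vectors have norm at most $2$, and suffixes have norm at most $2\sqrt k$.

\begin{lemma}\label{lem:width}
If $\zeta_1,\dots,\zeta_k$ are independent, identically distributed, symmetric and integrable, then $\E\|\sum_i\zeta_iH_i\|_*\ge\E|\zeta_1|\cdot k^{3/2}/40$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
In this proof $\eps=1-\rho$. Let $\Delta=\max_r\Delta_r$, which we may assume is finite, and put $T=(640\eps)^{-2}$. Clearly $\Delta\ge k>d/2$. If $T<k$, then $\sqrt k/\eps=640\sqrt{kT}\le640\Delta$ and we are done. So assume $T\ge k$, which also gives $\rho\ge1/2$.

Let $B(t)$ be the number of packets present at time $t$. Let $w_h(t)$ be their unfinished work for link $(h,+1)$ minus their unfinished work for link $(h,-1)$. Each packet contributes to $w(t)$ a convex combination of suffixes and the zero vector. Hence $\|w(t)\|_*\le2\sqrt kB(t)$.

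Consider the window $(t,t+T]$. Let $\zeta_i$ be the number of arrivals on $H_i$ minus the number on $-H_i$, and let $I(t)$ be the total idle time of all links in the window. Conservation of work gives
\[
\sum_i\zeta_iH_i~=~w(t+T)-w(t)+f,
\]
where $f_h$ is the difference between the busy times of the two links of stage $h$. Since $\sum_h|f_h|\le I(t)$, we have $\|f\|_*\le2I(t)$.

Each $\zeta_i$ is symmetric, with variance $\mu=2\rho T/k\ge1$ and fourth moment $3\mu^2+\mu\le4\mu^2$. H\"older's inequality gives $\E|\zeta_i|\ge\sqrt\mu/2\ge\sqrt{T/k}/2$. By Lemma~\ref{lem:width} and the triangle inequality,
\begin{equation}\label{eq:window}
\frac{k\sqrt T}{80}~\le~2\,\E I(t)+2\sqrt k\,\big(\E B(t)+\E B(t+T)\big).
\end{equation}

We now average over the windows inside $[0,T']$. Work arrives at total rate $2\rho k$, so the expected total idle time during $[0,T']$ is at most $2k\eps T'+k\,\E B(T')$. Packets arrive at total rate $2\rho$, so
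\[
\int_0^{T'}\E B(t)\,dt~\le~(2\Delta+o(1))T' .
\]
In particular, $\E B(T')/T'\to0$ along some sequence $T'\to\infty$. Integrate~\eqref{eq:window} over $0\le t\le T'-T$, divide by $T'$, and pass to the limit along this sequence. We obtain
\[
\frac{k\sqrt T}{80}~\le~4k\eps T+8\sqrt k\,\Delta .
\]
By the choice of $T$, the term $4k\eps T$ is half of the left side. Thus $\Delta\ge\sqrt{kT}/1280=\Omega(\sqrt d/\eps)$.
\end{proof}

The missing lemma follows from a volume argument in the style of Gluskin~\cite{Glu89}. We use two known results. The Gaussian correlation inequality~\cite{Roy14} says that the standard Gaussian measure of an intersection of closed, origin-symmetric convex sets is at least the product of their measures. The Blaschke--Santal\'o inequality~\cite{San49} says that an origin-symmetric convex body $\mathcal K\subseteq\R^k$ and its polar satisfy $\mathrm{vol}(\mathcal K)\,\mathrm{vol}(\mathcal K^\circ)\le\omega_k^2$, where $\omega_k\le(2\pi e/k)^{k/2}$ is the volume of the Euclidean unit ball.

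\begin{proof}[Proof of Lemma~\ref{lem:width}]
The body $\mathcal K$ is an intersection of $2k$ symmetric convex sets, one for each coordinate and one for each row $H_i$. By Kolmogorov's maximal inequality, each has Gaussian measure at least $3/4$. The Gaussian density is at most $(2\pi)^{-k/2}$, so
\[
\mathrm{vol}(\mathcal K)\ge(2\pi)^{k/2}(3/4)^{2k}\ge1\qquad\text{and hence}\qquad \mathrm{vol}(\mathcal K^\circ)\le(2\pi e/k)^k .
\]
The polar $\mathcal K^\circ$ is the unit ball of $\|\cdot\|_*$. If $\chi$ is uniform on $[-1,1]^k$, then $k^{-1/2}\sum_i\chi_iH_i$ is uniform on a cube of volume $2^k$. Its norm is at most $k/20$ with probability at most
\[
2^{-k}(k/20)^k(2\pi e/k)^k~=~(\pi e/20)^k~\le~1/2 .
\]
So $\E\|\sum_i\chi_iH_i\|_*\ge k^{3/2}/40$. By convexity, the same bound holds when the $\chi_i$ are independent uniform signs. Finally, write $\zeta_i$ as $|\zeta_i|$ times an independent uniform sign, and apply Jensen's inequality to the $|\zeta_i|$.
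\end{proof}

\section{Interval Routes via a Tree Embedding}\label{sec:intervals}

We embed the ordered links into a tree, as is done for the unit interval in~\cite{JKS19}. The resulting factorization is standard~\cite{MNT20}.

\begin{proof}[Proof of Corollary~\ref{cor:intervals}]
Number the links in the given order. Consider the dyadic blocks of links of sizes $1,2,4,\dots$ up to $d$. They form binary trees with $g=1+\lfloor\log_2d\rfloor$ levels. Every link lies in $g$ blocks, and every interval of at most $d$ links is a disjoint union of at most $2g$ blocks. So each route $r$ is a disjoint union of at most $2\kappa g$ blocks.

Index coordinates by blocks. Let $p_v$ be $g^{-1/2}$ times the indicator of the blocks that contain $v$, and let $q_r$ be $g^{1/2}$ times the indicator of the blocks chosen for $r$. This is a $\gamma$-factorization with $\gamma=g\sqrt{2\kappa}$, and Theorem~\ref{thm:gamma} applies.
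\end{proof}

\appendix
\section{Missing Proofs in Section~\ref{sec:balance}}\label{app}

\begin{proof}[Proof of Fact~\ref{fact:cross}]
Condition on the earlier rounds and write $M=M_{v,k}$. Put $t_0=0$, and let $t_{i+1}$ be the first time after $t_i$ at which $|M(t)-M(t_i)|\ge b/(2n)$. Every interval counted in the statement contains some $t_i$ with $i\ge1$, so it suffices to count these times.

Martingale increments are orthogonal, and the conditional variance remaining after any stopping time is at most $2\tau$. So, given the history up to $t_i$, the expected number of later times is at most
\[
2\tau\,(2n/b)^2~=~8n^2/\ell~\le~n^2 .
\]
By Markov's inequality, there are at least $2n^2$ later times with conditional probability at most $1/2$. The total number therefore reaches $2n^2j$ with probability at most $2^{-j}$, which gives the bound.
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:mgf}]
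Put $c_r=\pm\ip z{q_r}$, with the same sign for all $r$. Given the earlier rounds, the expectation of $\exp(\pm\ip z{\xi_k})$ is
\[
\exp\Big(\sum_r\lambda_r\tau u_r(k)\,(e^{c_r}-1-c_r)\Big)~\le~\exp\Big(2\tau\sum_r\lambda_rc_r^2\Big)~=~\exp(2\tau z^\top\Lambda z).
\]
Here we used $u_r(k)\le2$ and $e^c-1-c\le c^2$ for $|c|\le1$. Multiply by $e^{\pm Y}/2$, add the two cases and take expectations.
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:tail}]
We have $4\tau a^2=\ell/16$, $ab=\ell/8$ and $a\ge1/b$. Markov's inequality gives
\[
\p[|X|>b+x]~\le~\frac{e^{4\tau a^2}}{\cosh(a(b+x))}~\le~2e^{-\ell/16}e^{-x/b}~=~2\beta^4e^{-x/b}.
\]
For the supremum, use Doob's maximal inequality for the submartingale $\cosh(aM(t))$ instead.
\end{proof}

\end{document}
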